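\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
 {\renewcommand\theinnercustomthm{#1}\innercustomthm}{\endinnercustomthm}
\numberwithin{equation}{section}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fr}{Fr}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}

\title[Obstructions to pseudoisotopy in dimension 5]{Completeness of the two obstructions to pseudoisotopy in dimension 5}
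\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a pseudoisotopy of a compact smooth 5-manifold is isotopic to the identity when its two Hatcher--Wagoner obstructions vanish. Thus the classification of pseudoisotopies due to Hatcher, Wagoner and Igusa, which is known in dimensions at least 6 and false in dimension 4, holds in dimension 5 for every fundamental group.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $M$ be a compact connected smooth manifold with fundamental group $\pi$. We write $\cC(M)$ for its group of \emph{pseudoisotopies}, the diffeomorphisms of $M\times I$ which fix a neighborhood of $M\times0\cup\partial M\times I$. Repeated suspension gives the stable space $\cP(M)=\colim\cC(M\times I^k)$ and a homomorphism
\[
 s:\pi_0\cC(M)\to\pi_0\cP(M).
\]

Cerf \cite{Cerf} proved that $\pi_0\cC(M)=0$ if $\pi$ is trivial and $\dim M\ge5$. For arbitrary $\pi$, the work of Hatcher and Wagoner \cite{HW}, as corrected by Igusa \cite{I1,I2}, gives an exact sequence
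\begin{equation}\label{eq:stable}
 K_3\ZZ[\pi]\xrightarrow{\chi}Wh_1^+(\pi;\ZZ_2\oplus\pi_2M)\xrightarrow{\theta}\pi_0\cP(M)\xrightarrow{\Sigma}Wh_2(\pi)\to0
\end{equation}
and shows that $s$ is an isomorphism if $\dim M\ge6$. In dimension 4 the map $s$ need not be injective. Indeed, Budney and Gabai \cite{BG} found mapping classes of $S^1\times D^3$ of infinite order which are pseudoisotopic to the identity, while $\pi_0\cP(S^1\times D^3)$ has exponent $2$.

This leaves dimension 5, where Cerf's theorem holds but its extension to other fundamental groups has been missing. Recent applications of the classification still start in dimension 6; see \cite{FM,GN}. The \emph{image} of $s$ in low dimensions is the subject of Igusa's paper \cite{I4}, which treats dimension 4 and refers to a forthcoming sequel for dimension 5. Our question is about the \emph{kernel}: can a nontrivial pseudoisotopy of a 5-manifold escape both obstructions? It cannot.

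\begin{customthm}{A}[Theorem \ref{thm:A}]
For every compact connected smooth $5$-manifold $M$, the map $s:\pi_0\cC(M)\to\pi_0\cP(M)$ is an isomorphism.
\end{customthm}

The new assertion is injectivity. Surjectivity goes back to \cite{HW} and to the work announced in \cite{I4}, and we recover it on the way.

The difficulty lies in the second obstruction. This is read off from a ``lens-shaped model'' $f$, a path of functions on $M\times I$ in which one pair of critical points is born and later dies. In between, a $2$-sphere moves in a level surface and meets a $3$-sphere along a framed link in $S^2\times I$. The obstruction $\lambda(f)$ is the stable framed bordism class of this link. But a link in a $3$-manifold also has linking numbers and integer framings; the latter are studied in \cite{I4}. These obstruct the simplification of the link on which the proof in higher dimensions depends. We show that they have no effect on the pseudoisotopy $[f]$ beyond their contribution to $\lambda(f)$.

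\begin{customthm}{B}[Theorem \ref{thm:B}]
For $M$ as in Theorem A there is an exact sequence
\[
 K_3\ZZ[\pi]\xrightarrow{\chi}Wh_1^+(\pi;\ZZ_2\oplus\pi_2M)\xrightarrow{\Theta}\pi_0\cC(M)\to Wh_2(\pi)\to0
\]
in which $\Theta(\lambda(f))=[f]$ for every lens-shaped model $f$.
\end{customthm}

For example, if a diffeomorphism of $T^5$ or $S^1\times D^4$ is pseudoisotopic to the identity, then its square is isotopic to the identity. Other consequences are listed in Corollary \ref{cor:applications}.

We obtain the values of $\Theta$ on generators from the two-disk construction of \cite{I4}, carried out one dimension higher. To prove the relations we turn a loop of $2$-spheres in the level surface into a loop of self-embeddings of the $6$-dimensional handlebody below it. The resulting pseudoisotopy depends only on a class in the second homology of the classifying space of a monoid of such embeddings. This accounts at once for the linking numbers, the even framings and the image of $K_3$.

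The relation between handlebodies, their self-equivalences and $h$-cobordisms is modelled on Waldhausen's manifold approach \cite{Wa}. Homological use of handlebodies in higher dimensions appears in Krannich \cite{Kr}. The description of pseudoisotopies by loops of attaching spheres follows Gay \cite{Gay} and Krannich and Kupers \cite{KK}. The theorems of pseudoisotopy theory which we quote, apart from Cerf's, are stated in Section 1.

\section{Definition of the two obstructions}

All manifolds are compact and smooth, corners are rounded when necessary, and cobordisms are products along the boundary. We put $R=\ZZ[\pi]$.

\subsection{Basic setup}

We abbreviate $\pi_0\cC(X)$ to $c(X)$. A codimension zero embedding $X\to Y$ induces a homomorphism $c(X)\to c(Y)$, by extension by the identity, which depends only on the isotopy class of the embedding.

Let $\phi$ be the reflection of $X\times I$ in the second coordinate. The formula
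\[
 \varepsilon G=\big((G|_{X\times1})^{-1}\times\id\big)\circ\phi G\phi
\]
defines an involution of $c(X)$. It reverses products and commutes with the maps induced by embeddings \cite[Section 1]{I4}.

\subsection{Disjunction}

Let $P\subset X$ be a disjoint union of properly embedded disks. Let $CE(P,X)$ be the space of embeddings $P\times I\to X\times I$ which are the inclusion near $P\times0\cup\partial P\times I$ and meet $X\times1$, transversely, in the image of $P\times1$. If $\nu P$ is an open tubular neighborhood, isotopy extension gives an exact sequence
\begin{equation}\label{eq:CE}
 \pi_1CE(P,X)\xrightarrow{\partial}c(X\setminus\nu P)\to c(X)\to\pi_0CE(P,X).
\end{equation}

\begin{thm}\label{thm:disjunction}
Let $\dim X=n\ge5$. Let $P,Q\subset X$ be disjoint unions of disks as above, disjoint from each other, of dimensions $p,q\le n-3$.
\begin{enumerate}
\item $CE(P,X)$ is $(n-p-3)$-connected \cite{Hu,BLR}.
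\item $CE(P,X\setminus\nu Q)\to CE(P,X)$ is $(2n-p-q-4)$-connected. This is Morlet's lemma in the form given in \cite{Go}.
\item The suspension $CE(P,X)\to CE(P\times I,X\times I)$ is $(2n-p-5)$-connected \cite[Theorem A]{GKK}.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:handles}
Let $\dim X\ge5$ and let $Y$ be obtained from $X$ by attaching handles. Then $c(X)\to c(Y)$ is onto if all indices are at least $3$, and is an isomorphism if all indices are at least $4$. The group $c(X)$ is abelian.
\end{cor}

\begin{proof}
For the first two statements, apply \eqref{eq:CE} and Theorem \ref{thm:disjunction}(1) to one cocore at a time. It follows that every element of $c(X)$ has a representative supported over any given neighborhood of a $2$-skeleton of $X$. Two such skeleta can be made disjoint, so any two elements commute.
\end{proof}

Suppose that $H_t$, $t\in[0,1]/(0\sim1)$, is a bundle of cobordisms on $X$ whose fiber is a product, and that $\dim X\ge5$. Choose a path of diffeomorphisms $\Phi_t:H_0\to H_t$ starting at the identity and fixing $X$ and the sides. Then $\Phi_1$ gives an element of $c(X)$, the \emph{monodromy} of the bundle. Since $c(X)$ is abelian, it is independent of the product structure on $H_0$ and of the base point of the circle.

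\subsection{Lens-shaped models}

From now on $\dim M=5$. Following Cerf, we represent $G\in\cC(M)$ by a path of functions $f_t:M\times I\to I$ from the projection to the second coordinate of $G$, together with gradient-like vector fields. We write $[f]\in c(M)$ for the class of $G$.

We say that $f$ is a \emph{family with $g$ eyes} if it has the following form. First, $g$ independent pairs of critical points of indices $2,3$ are born. Next, the critical points move without handle slides, those of index $2$ staying below those of index $3$. Finally, the same $g$ pairs die, again independently. Here independence means that no trajectory joins a birth or death point to another critical point. For $g=1$ these are the \emph{lens-shaped models} of \cite{I4}.

\begin{thm}[{\cite[Part I, Chapters V and VI]{HW}}]\label{thm:first}
The map $\Sigma s:c(M)\to Wh_2(\pi)$ is onto. Every element of its kernel is represented by a family with $g$ eyes for some $g$.
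\end{thm}

The second statement is available from dimension 4 on; see also \cite{Ga,Si}. We can always increase $g$ by adding trivial eyes.

Put $\Lambda=\Omega_1^{fr}(\Omega M)=(\ZZ_2\oplus\pi_2M)[\pi]$. This is an $R$-bimodule, generated as a group by the elements $(w,\alpha)[\sigma]$. Let $\Lambda_e$ be the summand where $\sigma$ is the identity $e\in\pi$. The second obstruction group is
\[
 Wh_1^+=Wh_1^+(\pi;\ZZ_2\oplus\pi_2M)=\Lambda/\big(\Lambda_e+\langle rx-xr: r\in R,\ x\in\Lambda\rangle\big).
\]

In a lens-shaped model the middle level contains a moving attaching $2$-sphere and a belt $3$-sphere. Their intersections form a $1$-manifold $J\subset S^2\times I$, framed by the normal bundle of the belt sphere. Each point of $J$ is a trajectory between the two critical points and so determines a loop in $M$. The closed components of $J$ define
\[
 \lambda(f)\in Wh_1^+.
\]
This is the invariant denoted $\overline\lambda$ in \cite{I4}.

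\subsection{The stable theorem}

For a connected space $B$ with fundamental group $\Gamma$ there is Hopf's natural exact sequence
\begin{equation}\label{eq:Hopf}
 H_3(\Gamma)\xrightarrow{d}(\pi_2B)_\Gamma\to H_2(B).
\end{equation}
The second map is induced by the Hurewicz map, and $d$ is evaluation of the first Postnikov invariant.

Let $\cH_g^k$, $k\ge2$, be Waldhausen's monoid of self-equivalences of $M\vee\bigvee_gS^k$ over and under $M$, where the retraction to $M$ is replaced by a fibration. Then $\pi_0\cH_g^k=GL_g(R)$. For $k\ge3$ the Pontryagin--Thom construction identifies $\pi_1\cH_g^k$ with the group of matrices $\Mat_g(\Lambda)$. Let $\cH$ be the colimit over $g$ and $k$. Applying \eqref{eq:Hopf} to $B\cH$ gives
\begin{equation}\label{eq:chi}
 \chi:K_3R=H_3(St(R))\to H_3(GL(R))\xrightarrow{d}\Mat_\infty(\Lambda)_{GL(R)}\xrightarrow{\ \mathrm{trace}\ }Wh_1^+.
\end{equation}

\begin{thm}[\cite{HW,I1,I2}; see also \cite{Wa,WJR}]\label{thm:stable}
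The sequence \eqref{eq:stable} is exact, where $\chi$ is the map \eqref{eq:chi} and $\theta$ satisfies $\theta(\lambda(f))=s[f]$ for every lens-shaped model $f$.
\end{thm}

\section{Constructing pseudoisotopies using loops of spheres}

Until the proof of Theorem \ref{thm:A} we assume:
\begin{equation}\label{eq:boundary}
 \text{$\partial M$ has a component $\partial_0M$ for which $\pi_1\partial_0M\to\pi$ is onto.}
\end{equation}

\subsection{The handlebody}

Add a collar to $M$. In a ball in the new copy of $\partial_0M$ take $g$ separate Hopf links $S^1\sqcup S^2$ with standard framings. Attaching a $2$-handle and a $3$-handle along each link gives
\[
 V\cong M\#g(S^2\times S^3).
\]
Attaching only the $2$-handles gives a submanifold $N\subset V$, and attaching only the $3$-handles gives $N^*\subset V$. In each of these the handles are attached trivially. In particular, cancelling the $2$-handles of $N$ and adding a collar gives an inclusion
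\[
 j:N\to M^+\cong M.
\]

Let $W=N\times I$. Its boundary is the union of $M=M\times0$ and a copy of $V$, in which $N$ appears as $N\times1$. As a cobordism from $M$ to $V$, the $6$-manifold $W$ is a collar on $M$ with $g$ trivial $2$-handles. We denote their belt spheres by $b_1,\dots,b_g\subset V$, and the standard framed $2$-spheres in $N$ by $a_1,\dots,a_g$. We have
\[
 W\simeq M\vee\textstyle\bigvee_gS^2,\qquad \pi_2V=\pi_2W=\pi_2M\oplus L,
\]
where $L$ is the free $R$-module on $a_1,\dots,a_g$.

\begin{lem}\label{lem:NV}
The inclusion induces an isomorphism $c(N)\cong c(V)$.
\end{lem}

\begin{proof}
Surjectivity follows from Corollary \ref{cor:handles}. Let $P$ be the union of the $2$-dimensional cocores of the $3$-handles. Then $V\setminus\nu P\cong N$ and $N^*\setminus\nu P\cong M$. We claim that
\begin{equation}\label{eq:compare}
 \pi_1CE(P,N^*)\to\pi_1CE(P,V)
\end{equation}
is an isomorphism.

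By Theorem \ref{thm:disjunction}(3), suspension is $3$-connected on both sides. So we may first multiply by $I$. Let $Z$ be obtained from $V\times I$ by attaching $3$-handles along the spheres $a_i\times1$. These cancel the $2$-handles, away from $P\times I$. Hence the composite
\[
 CE(P\times I,N^*\times I)\to CE(P\times I,V\times I)\to CE(P\times I,Z)
\]
is a homotopy equivalence. The second map is $2$-connected by Theorem \ref{thm:disjunction}(2) with $n=6$ and $p=q=3$. So both maps are isomorphisms on $\pi_1$, proving the claim.

The handles of $N^*$ can be cancelled by further handles, so $c(M)\to c(N^*)$ is split injective. Thus $\partial$ vanishes in the sequence \eqref{eq:CE} for $N^*$. By \eqref{eq:compare} and naturality it vanishes in the sequence for $V$.
\end{proof}

This lets us define a homomorphism
\[
 r:c(V)\cong c(N)\xrightarrow{j_*}c(M).
\]
We will need to know that handle slides do not change $r$. The following lemma is proved in Section 5.

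\begin{lem}\label{lem:slide}
Let $i\ne k$ and $\sigma\in\pi$. There is a diffeomorphism $\psi$ of $N$, equal to the identity near $M$, such that
\begin{enumerate}
\item $\psi_*a_i=a_i+\sigma a_k$ and $\psi_*a_l=a_l$ for $l\ne i$;
\item $j\psi$ is isotopic to $j$.
\end{enumerate}
\end{lem}

\subsection{Loops of spheres}

A \emph{system} is an embedding $A=(A_1,\dots,A_g)$ of $g$ framed $2$-spheres in the interior of $V$. It is \emph{dual} if each $A_i$ meets $b_i$ transversely in one point and misses the other $b_k$. Let $H(A)$ be $W$ with $3$-handles attached along $A$.

For a dual system, cancellation of handles gives a product structure on $H(A)$. We use the standard fact that this cancellation can be done continuously in families and is unique up to homotopy \cite{Cerf,HW}. A loop $\ell=(A^t)$ of systems based at $a=(a_i)$ gives a bundle $H(A^t)$. We denote its monodromy by $[\ell]\in c(M)$.

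\begin{lem}\label{lem:loops}
For every family $f$ with $g$ eyes there is a loop $\ell$ with $[\ell]=[f]$. It consists of the path of attaching spheres of $f$, followed by a path of dual systems.
\end{lem}

\begin{proof}
Just after the births, the lower half of $M\times I$ is $W$ and the $3$-handles are attached along $a$. As there are no handle slides, the attaching circles of the $2$-handles then move by an isotopy. So we can identify all the lower halves with $W$, relative to $M$ and preserving the belt spheres. The family becomes a path $A^t$ from $a$ to a dual system $A=A^1$.

The product structures given by cancellation at the two ends are those of the functions $f_0$ and $f_1$. If we close up the path through dual systems, the monodromy is therefore $[f]$. It remains to join $A$ to $a$ through dual systems.

Reparametrize $A_i$ so that it meets $b_i$ at its base point. The track of the base point, closed up in $b_i$, gives an element of $\pi$. The equivariant intersection number with $b_i$ is constant along the path, so this element is trivial and the sign of the intersection is unchanged. We can thus isotope $A$, through dual systems, to agree with $a$ near $b=\bigcup b_i$, framings included. Moreover $A_i$ and $a_i$ are homotopic as based maps.

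The group $\pi_2(V\setminus b)=\pi_2M$ injects into $\pi_2V$. So the disks of $A$ and $a$ outside a tubular neighborhood of $b$ are homotopic there, relative to their boundaries. A generic homotopy of surfaces in a $5$-manifold is an isotopy except for finitely many crossings.

Each crossing can be replaced by an isotopy, by the light bulb trick. Its effect is to tube some $A_i$ to a meridian $2$-sphere of some $A_k$. Slide this meridian along $A_k$ until it lies in a nearby parallel copy $b_k'$ of $b_k$, around the single point of $A\cap b_k'$. It bounds a complementary $3$-ball in $b_k'$ which misses $A$ and $b$. By general position the tube misses the interior of this ball. Shrink the meridian across the ball and withdraw the tube.

This joins $A$ to $a$ through dual systems. The framings agree at the end, up to homotopy, since $\pi_2SO(3)=0$.
\end{proof}

\subsection{Two disks}

Take $g=1$ and write $a,b$ for the two spheres. Suppose that $D_p\subset b$ and $D_q\subset V$ are embedded $3$-disks with these properties:
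\begin{enumerate}
\item $D_q\cap a$ is a $2$-disk in $\partial D_q$;
\item $D_q$ meets $b$ transversely in a single circle, interior to both $D_q$ and $D_p$.
\end{enumerate}
The circle has an invariant $(w,\alpha)[\sigma]\in\Lambda$. Here $w$ is the parity of its framing in $D_q$, induced by the normal bundle of $b$. The loop $\sigma$ goes from $a\cap b$ to the circle in $a\cup D_q$ and returns in $b$. The class $\alpha$ is the image in $\pi_2M$ of the sphere formed by null-homotopies of the circle in the two disks.

The next lemma adapts \cite[Lemma 2.1]{I4}. It is proved in Section 5.

\begin{lem}\label{lem:disks}
Let $\sigma\in\pi$ and $\alpha\in\pi_2M$. There is a pair of disks with invariant $(w,\alpha)[\sigma]$ for some $w$. There is also a pair with invariant $(1,0)[\sigma]$.
\end{lem}

\begin{cor}\label{cor:generate}
The invariants $\lambda(f)$ of lens-shaped models generate $Wh_1^+$.
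\end{cor}

\begin{proof}
Create a cancelling pair and push the attaching sphere $a$ across $D_q$. Since $\partial D_q$ misses $b$, the new sphere is again dual and we can cancel the pair. The only closed component of $J$ is the circle $D_q\cap D_p$.
\end{proof}

\section{Moving the spheres into dimension 6}

\subsection{Self-embeddings}

Consider the topological monoids
\[
 \cG\subset\cX\to\cM.
\]
Here $\cG$ consists of the diffeomorphisms of $W$ and $\cX$ of the embeddings $W\to W$, in both cases equal to the identity near $M$. An embedding need not preserve $V$. The monoid $\cM$ consists of all maps $W\to W$ fixing $M$. Thus $\cM\simeq(\Omega^2W)^g$ and $\pi_1\cM=(\pi_3W)^g$. The base point is always the identity.

Let $\pi_1(\cX,\cG)$ be the group of homotopy classes of paths $e_t$ in $\cX$ from the identity to $\cG$, under pointwise composition. Put $W^+=W\cup V\times I$. Such a path extends to an isotopy $\Phi_t$ of $W^+$ fixed near the boundary. The restriction of $\Phi_1$ to $V\times I$ is the identity near $V\times1$ and the sides, so $\phi\Phi_1\phi\in\cC(V)$. Define
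\[
 \kappa:\pi_1(\cX,\cG)\to c(V),\qquad \kappa[e_t]=\varepsilon[\phi\Phi_1\phi].
\]
This is a homomorphism because $c(V)$ is abelian. By construction
\begin{equation}\label{eq:equivariance}
 \kappa(h\xi h^{-1})=(h|_V)_*\kappa(\xi)\qquad\text{for }h\in\cG.
\end{equation}
If $e_t$ is a loop, then $\kappa[e_t]$ is the class of $\Phi_1|_{V\times I}$. In other words, it is the monodromy of the complements of $e_t(W)$ in $W^+$, regarded as cobordisms on $e_t(V)$. Restricting to loops, we put
\[
 \rho=r\kappa:\pi_1\cX\to c(M).
\]

\begin{lem}\label{lem:X}\leavevmode
\begin{enumerate}
\item $\pi_0\cX\to\pi_0\cM$ is injective.
\item $\pi_1\cX\to\pi_1\cM$ is onto.
\item $\kappa$ vanishes on the kernel of $\pi_1\cX\to\pi_3(W,M)^g$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $W$ as a collar $M\times I$ with $2$-handles, and extend the cores of the handles down to $M$ by vertical annuli. Restriction identifies $\cX$, up to homotopy, with the space of framed embeddings of these $g$ disks relative to their boundaries. By Smale--Hirsch theory, the corresponding space $\cI$ of framed immersions is equivalent to $(\Omega^2\Fr W)^g$, where $\Fr W$ is the frame bundle.

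A generic $1$-parameter family of surfaces in a $6$-manifold has no double points. Hence $\cX\to\cI$ is bijective on $\pi_0$ and onto on $\pi_1$. Since $\pi_2SO(6)=0$, we get (1) and (2).

Call a loop of framed disks a \emph{collar loop} if only the annuli move, and they move inside $M\times I$ relative to both ends. We first show that $\kappa$ vanishes on collar loops. A collar loop extends to an isotopy $\Phi_t$ of $M\times I$, fixed near the boundary, with $\Phi_1$ equal to the identity near the annuli. So $\Phi_1$ is a pseudoisotopy of the exterior $M'\subset M$ of the attaching circles. Identifying $(W^+,W)$ with the pair consisting of $W$ and a thin neighborhood of $M$ and the disks, we see that $\kappa$ of the loop is the image of $[\Phi_1]$ under $c(M')\to c(V)$. The isotopy $\Phi_t$ shows that $[\Phi_1]$ vanishes in $c(M)$. As $M$ is obtained from $M'$ by attaching handles of indices $4$ and $5$, it vanishes in $c(M')$ by Corollary \ref{cor:handles}.

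It now suffices to show that collar loops generate the kernel in (3). We have $\pi_3(\Fr W,\Fr(M\times I))=\pi_3(W,M)$. So the image in $\pi_1\cI$ of an element of the kernel comes from $(\pi_3\Fr(M\times I))^g$. By Smale--Hirsch theory and general position it is also the image of a collar loop. After subtracting that loop, we may assume that our loop bounds a disk in $\cI$.

A generic disk contains finitely many immersions which are not embeddings, each with one double point. Our loop is the sum of small loops around these parameter values. These are the generators of Dax \cite{Dax}: one sheet sends a finger along a short arc to another sheet, circles it and returns. Such a loop can be supported in any neighborhood of the arc. Transport it to the base point of $\cX$ by an ambient isotopy. The arc becomes an arc in $W$ joining two points of the standard disks. Slide its ends into the annuli. By general position it misses the $4$-dimensional cocores, so it can be pushed into $M\times I$. The loop is then a collar loop.
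\end{proof}

\subsection{Exchanging the handles}

Let $\ell=(A^t)$ be a loop of systems based at $a$. The track of the base point of $A_i^t$ is null-homotopic, since its class in $\pi$ fixes $a_i\in L$. Rotating the normal framing by a loop in $SO(3)$ changes neither the spheres nor $[\ell]$. After doing so if necessary, the loop of frames at each base point is null-homotopic. We can therefore deform $\ell$ to be stationary near the base points.

By general position we may also assume that the moving spheres miss fixed arcs from the base points to $\partial V$, except at the base points themselves. Each $A_i^t$ is now a loop in $\Omega^2W$. These loops give an element
\[
 \langle\ell\rangle\in(\pi_3W)^g=\pi_1\cM.
\]

\begin{prop}\label{prop:exchange}
There is an element $\bar\ell\in\pi_1\cX$ which maps to $\langle\ell\rangle$ and satisfies $\rho(\bar\ell)=[\ell]$.
\end{prop}

\begin{proof}
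Take a second set of $g$ trivial $2$-handles, attached near $\partial M$ and away from the first set and the moving spheres. Denote the corresponding objects by $W',V',N',a_i',b_i'$. Attach both sets of handles to $M\times I$. In the upper boundary, tube $A_i^t$ to $a_i'$ along the fixed arc to get a loop of framed spheres $\widehat A_i^t$ representing $a_i-a_i'$. Let $Y_t$ be the result of attaching $3$-handles along $\widehat A^t$. It contains both $W$ and $W'$, and we look at the complement of each.

For every $t$, the system $\widehat A^t$ is dual to the spheres $b_i'$. So the complements of $W$ in $Y_t$ form a trivial bundle of cobordisms. This gives a loop of diffeomorphisms $Y_t\cong W^+$ relative to $W$, and hence a loop of embeddings
\[
 e_t:W'\subset Y_t\cong W^+.
\]
Up to homotopy, $e_t$ is the restriction of a family of retractions $Y_t\to W$, and such a family is unique up to homotopy. One is obtained by sending the sphere $a_i'$ to $A_i^t$, since this extends canonically over the $3$-cells. Thus $e_t$ sends $a_i'$ to $A_i^t$ as a loop of based maps. Identify $W'$ with $W$. Then $e_0$ is homotopic to the inclusion, and so isotopic to it by Lemma \ref{lem:X}(1). As $\pi_1\cX$ is abelian, the free loop $e_t$ defines $\bar\ell\in\pi_1\cX$, with image $\langle\ell\rangle$.

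The complement of $W'$ in $Y_t$ is $V'\times I$ with the first set of $2$-handles and the $3$-handles attached. Its monodromy is $\kappa(\bar\ell)$. All these handles are attached over $N'\subset V'$, which contains the spheres $a_i'$. So $r\kappa(\bar\ell)$ is the monodromy of the same family of handles after including $N'$ in $M^+$. There the $a_i'$ bound disjoint $3$-balls which miss everything else. Shrinking across these balls deforms the loop $\widehat A^t$ to $A^t$. Hence $r\kappa(\bar\ell)=[\ell]$.
\end{proof}

\subsection{Dependence on homology}

Let $E\subset\pi_0\cX$ be the group generated by the diffeomorphisms $\psi\times\id$ of $W=N\times I$, with $\psi$ as in Lemma \ref{lem:slide}. By Lemma \ref{lem:X}(1), the action on $L$ identifies $E$ with the group $E_g(R)$ generated by elementary matrices. Let $\cG_E$, $\cX_E$, $\cM_E$ and $(\cH_g^2)_E$ be the unions of the components lying over $E$. Then $\pi_1B\cX_E=E$ and $\pi_2B\cX_E=\pi_1\cX$.

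\begin{prop}\label{prop:homology}
The map $\rho$ factors through the Hurewicz map $\pi_2B\cX_E\to H_2(B\cX_E)$. In particular it is defined on the coinvariants $(\pi_1\cX)_E$, and it vanishes on the image of $d:H_3(E)\to(\pi_1\cX)_E$.
\end{prop}

\begin{proof}
Let $F$ be the homotopy fiber of $B\cG_E\to B\cX_E$. It is connected since $\pi_0\cG_E\to E$ is onto. Its fundamental group is $\pi_1(\cX,\cG)$, on which $\pi_0\cG_E$ acts by conjugation. Since $c(M)$ is abelian, $r\kappa$ is defined on $H_1(F)$.

The diffeomorphism $h=\psi\times\id$ restricts to $\psi$ on $N\subset V$, and $j_*\psi_*=j_*$ by Lemma \ref{lem:slide}(2). Therefore $r\circ(h|_V)_*=r$. By \eqref{eq:equivariance}, $r\kappa$ is invariant under a generating set of $E$, so it is defined on $H_1(F)_E$.

Finally, the boundary map $\pi_2B\cX_E\to\pi_1F\to H_1(F)_E$ is, up to sign, the Hurewicz map followed by the differential $H_2(B\cX_E)\to H_1(F)_E$ of the Serre spectral sequence. This proves the first statement. The second follows from \eqref{eq:Hopf}.
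\end{proof}

\section{Eliminating the unstable invariants}

\subsection{Linking numbers and framings}

We write $\pi_1\cM=\Hom_R(L,\pi_3W)$. Conjugation by $u\in E$ sends $\xi$ to $u_*\circ\xi\circ u^{-1}$. The universal cover of $W$ is equivalent to the wedge of the universal cover of $M$ and a bouquet of $2$-spheres. Hence
\[
 \pi_3(W,M)=\Gamma(L)\oplus(\pi_2M\otimes L).
\]
Here $\Gamma(L)$ is Whitehead's quadratic functor, generated by the composites $x\circ\eta$ of $x\in L$ with the Hopf map. The second summand is generated by the Whitehead products $[\alpha,x]$.

Taking framed inverse images of the $g$ cocores gives a homomorphism
\begin{equation}\label{eq:PT}
 \pi_3(W,M)\to\Lambda^g=(\ZZ_2\oplus\pi_2M)\otimes L.
\end{equation}
If we identify $\pi_3(W,M)$ with $\pi_3$ of the homotopy fiber of $W\to M$, this is the map to stable homotopy. It is onto, and its kernel is generated by the Whitehead products $[x,y]$ with $x,y\in L$. These products record the linking numbers and, through $[x,x]=2(x\circ\eta)$, the even framings. Define $\tr$ to be the composite
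\[
 \pi_1\cX\to\pi_1\cM\to\Hom_R(L,\pi_3(W,M))\to\Mat_g(\Lambda)\xrightarrow{\ \mathrm{trace}\ }Wh_1^+.
\]
It is onto by Lemma \ref{lem:X}(2).

\begin{lem}\label{lem:trace}
For $g\ge4$ there is a unique homomorphism $\Theta_g:Wh_1^+\to c(M)$ with $\rho=\Theta_g\circ\tr$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:X} and Proposition \ref{prop:homology}, $\rho$ is defined on the $E$-coinvariants of $\Hom_R(L,\pi_3(W,M))$. We reduce these to $Wh_1^+$ in three steps.

\emph{Step 1: Whitehead products.} Let $\{i;x,y\}$ be the homomorphism sending $a_i$ to $[x,y]$ and the other basis elements to zero. It is symmetric and biadditive in $x,y\in L$. We show that $\{i;\sigma a_k,\tau a_l\}$ vanishes in the coinvariants for all $\sigma,\tau\in\pi$.

Choose $m\notin\{i,k,l\}$. Put $\xi=\{i;\sigma a_k,\tau a_m\}$, and let $u$ be the elementary matrix $a_m\mapsto a_m+a_l$. If $l\ne i$, then
\[
 u\xi u^{-1}-\xi=\{i;\sigma a_k,\tau a_l\}.
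\]
By symmetry this settles every case except $k=l=i$. In that case
\[
 u\xi u^{-1}-\xi=\{i;\sigma a_i,\tau a_i\}-\{m;\sigma a_i,\tau a_m\}-\{m;\sigma a_i,\tau a_i\},
\]
and the last two terms are already known to vanish. So $\rho$ is defined on $\Mat_g(\Lambda)_E$.

\emph{Step 2: the trace.} Let $e_{ik}$ be the matrix units, and let $x\in\Lambda$, $v\in R$. For distinct $i,k,l$, conjugating $xe_{ik}$ by $1+e_{kl}$ changes it by $-xe_{il}$. So off-diagonal entries vanish in the coinvariants. Conjugating $xe_{ki}$ by $1+ve_{ik}$ changes it by
\[
 vx\,e_{ii}-xv\,e_{kk}-vxv\,e_{ik}.
\]
It follows that the trace is an isomorphism from $\Mat_g(\Lambda)_E$ to $\Lambda/\langle vx-xv\rangle$.

\emph{Step 3: the summand $\Lambda_e$.} This is generated by the traces of the homomorphisms $a_1\mapsto a_1\circ\eta$ and $a_1\mapsto[\alpha,a_1]$, for $\alpha\in\pi_2M$, which are zero on the other basis elements. Represent $\alpha$ by an embedded sphere and join it by an arc to a ball containing the attaching circles of $W$. A regular neighborhood $M_1\subset M$ of the union is simply connected.

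The proof of Lemma \ref{lem:X}(2), applied to $M_1$, realizes these homomorphisms by loops of framed disks in the union of $M_1\times I$ and the handles. On such a loop, $\kappa$ takes its value in the image of $c(M_1\#g(S^2\times S^3))$. This group is zero by Cerf's theorem.
\end{proof}

\subsection{Proof of the main theorems}

\begin{prop}\label{prop:Theta}
The homomorphism $\Theta=\Theta_g$ is independent of $g\ge4$ and has the following properties.
\begin{enumerate}
\item $s\Theta=\theta$.
\item The image of $\Theta$ contains the kernel of $\Sigma s$.
\item $\Theta\chi=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $f$ be a lens-shaped model. Take the loop given by Lemma \ref{lem:loops}, and add $g-1$ stationary cancelling pairs to get a loop $\ell$. Proposition \ref{prop:exchange} gives $\bar\ell$ with $\rho(\bar\ell)=[f]$.

The cocore of the first handle meets $V$ in $b_1$. So, by \eqref{eq:PT}, $\tr(\bar\ell)$ is the framed bordism class of the intersections of the moving sphere with $b_1$. The path of dual systems only prolongs the arc component of $J$, and this component contributes an element of $\Lambda_e$. Thus $\tr(\bar\ell)=\lambda(f)$ and
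\[
 \Theta_g(\lambda(f))=[f].
\]
The two-disk models of Corollary \ref{cor:generate} show that this formula determines $\Theta_g$. Hence $\Theta_g$ is independent of $g$, and (1) follows from Theorem \ref{thm:stable}.

By Theorem \ref{thm:first}, Lemma \ref{lem:loops} and Proposition \ref{prop:exchange}, every element of the kernel of $\Sigma s$ is in the image of $\rho$ for some $g\ge4$. This gives (2).

For (3), let $z\in K_3R$. Its image in $H_3(E(R))$ comes from a class $z_g\in H_3(E_g(R))$ for some $g\ge4$. Consider the maps
\[
 B\cX_E\longrightarrow B\cM_E\longleftarrow B(\cH_g^2)_E\longrightarrow B\cH,
\]
where the middle one forgets the retraction to $M$. The first two are isomorphisms on $\pi_1$, and the third induces $E_g(R)\to GL(R)$. On $\pi_2$, all three commute with the maps to $\Mat_\infty(\Lambda)$, because \eqref{eq:PT} is stabilization. The naturality of $d$ therefore gives $\tr(dz_g)=\chi(z)$, where $dz_g$ is computed in $B\cX_E$. Hence
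\[
 \Theta\chi(z)=\rho(dz_g)=0
\]
by Proposition \ref{prop:homology}.
\end{proof}

We now drop the assumption \eqref{eq:boundary}.

\begin{thm}[Theorem A]\label{thm:A}
For every compact connected smooth $5$-manifold $M$, the map $s:\pi_0\cC(M)\to\pi_0\cP(M)$ is an isomorphism.
\end{thm}

\begin{proof}
Remove from $M$ an open regular neighborhood of a bouquet of circles generating $\pi$. The result satisfies \eqref{eq:boundary}, and $M$ is recovered from it by attaching handles of indices $4$ and $5$. By Corollary \ref{cor:handles}, applied also to products with cubes, this changes neither $\pi_0\cC$ nor $\pi_0\cP$. So we may assume \eqref{eq:boundary} and use Proposition \ref{prop:Theta}.

Suppose that $s(x)=0$. Then $x=\Theta(y)$ for some $y$, and $\theta(y)=s\Theta(y)=0$. By Theorem \ref{thm:stable}, $y=\chi(z)$ for some $z$. Thus $x=\Theta\chi(z)=0$.

The image of $s$ contains the image of $\theta=s\Theta$, which is the kernel of $\Sigma$. It also maps onto $Wh_2(\pi)$ by Theorem \ref{thm:first}. So $s$ is onto.
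\end{proof}

\begin{thm}[Theorem B]\label{thm:B}
For every compact connected smooth $5$-manifold $M$, the sequence \eqref{eq:stable} remains exact with $\pi_0\cC(M)$ in place of $\pi_0\cP(M)$ and $\Theta=s^{-1}\theta$ in place of $\theta$. Every lens-shaped model $f$ satisfies $[f]=\Theta(\lambda(f))$.
\end{thm}

\begin{proof}
Combine Theorems \ref{thm:stable} and \ref{thm:A}.
\end{proof}

\begin{cor}\label{cor:applications}
Let $M$ be a compact connected smooth $5$-manifold.
\begin{enumerate}
\item If $\pi_2M=0$ and $Wh_2(\pi)=0$, then the square of every diffeomorphism pseudoisotopic to the identity is isotopic to the identity, relative to $\partial M$.
\item If $\pi$ is finite, the mapping classes of $M$ which are pseudoisotopic to the identity form a finitely generated abelian group.
\item A stably trivial pseudoisotopy of a compact connected $4$-manifold $X$ becomes trivial after one suspension.
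\end{enumerate}
\end{cor}

\begin{proof}
The mapping classes in (1) and (2) form a quotient of $\pi_0\cC(M)$. In (1), this group is in turn a quotient of the $\ZZ_2$-vector space $Wh_1^+(\pi;\ZZ_2)$. In (2), $\pi_2M$ is finitely generated and so is $K_2\ZZ[\pi]$ \cite{Ku}. Hence $Wh_1^+$ and $Wh_2(\pi)$ are finitely generated. Part (3) is Theorem \ref{thm:A} for $X\times I$.
\end{proof}

\section{Construction of the disks}

It remains to prove Lemmas \ref{lem:disks} and \ref{lem:slide}.

\begin{proof}[Proof of Lemma \ref{lem:disks}]
It suffices to find a $3$-disk $D_1\subset V\setminus a$ which meets $b$ transversely in one interior circle with the required $(w,\alpha)$. We then join $a$ to $\partial D_1$ by a thin $3$-dimensional tube along an arc representing $\sigma$. By general position the interior of the arc misses $a$, $b$ and $D_1$. The union of the tube and $D_1$ is $D_q$.

For the first pair we use the construction of \cite[Section 4]{I4}. Represent $\alpha$ by an embedded sphere $S\subset M$. Its normal bundle has rank $3$ and so splits off a trivial line. Thus $S$ has a neighborhood $T\times[-2,2]$, where $T\to S$ is a $2$-disk bundle. Choose concentric $2$-disks $\Delta_0\subset\operatorname{int}\Delta\subset S$ and put
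\[
 D_p=\Delta\times[-1,1].
\]
We can regard $V$ as the result of surgery on the unknotted $2$-sphere $\partial D_p$. Then $a$ is a small meridian of $\partial D_p$, and $b$ is $D_p$, slightly shrunk and capped off.

The restriction of $T$ to $\partial\Delta_0$ is a solid torus. Choose a section of the circle bundle $\partial T$ over the disk $S\setminus\operatorname{int}\Delta_0$, and thicken it in the circle direction. This gives a $2$-handle attached to the solid torus along a longitude. Their union is a $3$-disk $D_1\subset T\times0$. It meets $S$ only in $\partial\Delta_0$. So it misses $\partial D_p$ and meets $D_p$ transversely in that circle.

The circle bounds $\Delta_0$ in $D_p$. In $D_1$ it bounds the union of a radial annulus and the section. These two disks form a sphere homotopic to $S$, as required. Here $S$ is based by a path in $D_p$, independently of the tube, so every $\alpha$ occurs for every $\sigma$.

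For the second pair, let $S^2\times D^3$ be a tubular neighborhood of a parallel copy of $a$. It meets $b$ in a fiber $D_p=x_0\times D^3$. Let $\eta:D^3\to S^2$ represent the Hopf map, with $\eta(\partial D^3)$ a point other than $x_0$ and with $\eta^{-1}(x_0)$ a single regular circle. Put
\[
 D_1=\{(\eta(y),y):y\in D^3\}.
\]
This is embedded because it is a graph. It meets $b$ in one circle, whose framing is the Hopf invariant $1$. The class $\alpha$ is zero since $S^2\times D^3\to M$ is null-homotopic.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:slide}]
Let $N_0$ be $N$ without its $i$-th handle, and let $Y$ be the closure of $M^+\setminus N_0$. The core of the $i$-th handle is a framed $2$-disk $\delta\subset Y$ with boundary in $\partial N_0$. The $3$-handle $D^3\times D^2$ which cancels the $k$-th handle also lies in $Y$. Its attaching sphere $S^2\times0\subset\partial N_0$ represents $a_k$.

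Choose an axis $\gamma$ of $D^3$, a half-disk $\beta\subset D^3$ bounded by $\gamma$ and a meridian of $S^2$, and a radius $\varrho$ of $D^2$. By \eqref{eq:boundary} there is an arc in $\partial N_0$ from $\partial\delta$ to $S^2\times\partial D^2$ representing $\sigma$. Push a finger of $\partial\delta$ along this arc into $S^2\times D^2$, dragging $\delta$ with it. We can arrange that
\[
 \delta\cap(D^3\times D^2)=(\gamma\times\varrho)\cup(\beta\times0),
\]
with the corner rounded, since this piece is parallel to the boundary across $\beta\times\varrho$.

Now rotate $D^3$ once about $\gamma$. This fixes $\delta$ near $D^3\times\partial D^2$, so it defines a loop of embedded disks in $(Y,\partial N_0)$. Their boundaries sweep once over $S^2\times0$. Part of the disk is stationary, so the loop lifts to a loop of framed disks. Including the finger move and its reverse, we obtain a loop of embeddings of the $i$-th handle, based at its original position.

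Extend the motion of the attaching region to an isotopy of $N_0$ supported in a collar of its boundary. Together with the motion of the handle, this gives a path of embeddings $j_t:N\to M^+$, fixed near $M$, with $j_0=j$ and $j_1(N)=j(N)$. Put $\psi=j^{-1}j_1$. Then (2) holds.

The restriction of $\psi$ to $N_0$ is isotopic to the identity relative to $M$, so $\psi_*a_l=a_l$ for $l\ne i$. The class $a_i$ changes by the trace of the attaching circle, which is $\pm\sigma a_k$. Choosing the direction of rotation gives (1).
\end{proof}

\end{document}
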